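\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem*{NoNumberTheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ann}{\mathbb{A}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Braids of minimum dilatation on any number of strands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37E30. Secondary: 57K20}
\keywords{pseudo-Anosov homeomorphisms, braids, Markov partitions}

\begin{abstract}
We determine the minimum dilatation of pseudo-Anosov braids on $N$ strands for every $N$, including the values $N=10,12,14,18,22,26$ left open by Tsang and Zeng. For $N\ge5$, $N\neq6$, we show that there are exactly two minimizing braids up to the obvious symmetries. The proof uses a Markov partition and needs no computer search.
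\end{abstract}

\maketitle

\section{Introduction}

Let $\delta_N$ be the smallest dilatation of a pseudo-Anosov braid on $N$ strands. The value $\delta_3$ comes from the torus. Train track automata gave $\delta_4$~\cite{SKL} and $\delta_5$~\cite{HS}, and Lanneau and Thiffeault~\cite{LT} reached $N=8$ by testing reciprocal polynomials against the Lefschetz formula. For larger $N$, candidates were built by Hironaka and Kin~\cite{HK} and by Venzke~\cite{Venzke}. Tsang and Zeng~\cite{TZ} proved, with computer assistance, that a braid which beats the candidate has dilatation at least $14.5^{1/N}$. This gives $\delta_N$ for all $N$ except $10,12,14,18,22$ and $26$. They also found the singularities of the minimizing braids, but left their classification open. In this paper we settle both questions.

For positive integers $p\le q$, let $\lambda_{p,q}$ be the largest root of
\[
X^{p+q}-2X^{q}-2X^{p}+1 .
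\]
When $p$ and $q$ are coprime, Kin and Takasawa~\cite[\S3]{KT} describe a pseudo-Anosov homeomorphism $\phi_{p,q}$ of the sphere with dilatation $\lambda_{p,q}$. It is the monodromy of the class $(p,q,0)$ of the magic manifold. It has two fixed points with $p$ and $q$ prongs, and its other singularities are $p+q$ one-pronged points.

\begin{Theorem}\label{theo:main}
For every $N\ge3$, the number $\delta_N$ is the least of the $\lambda_{p,q}$ with $\gcd(p,q)=1$ and $p+q\le N$. The best pair is given on the left below, and the six values left open in~\cite{TZ} are on the right.
\begin{center}
\smallskip
\begin{tabular}{ll}
\hline
$N$ & $(p,q)$\\
\hline
$2k+1$ & $(k,k+1)$\\
$4k$ & $(2k-1,2k+1)$\\
$4k+2\ge14$ & $(2k-1,2k+3)$\\
$6$ & $(2,3)$\\
$10$ & $(4,5)$\\
\hline
\end{tabular}
\qquad
\begin{tabular}{lll}
\hline
$N$ & $\delta_N\simeq$ & polynomial\\
\hline
10 & 1.34372 & $X^9-2X^5-2X^4+1$\\
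12 & 1.25141 & $X^{12}-2X^7-2X^5+1$\\
14 & 1.22257 & $X^{14}-2X^9-2X^5+1$\\
18 & 1.16432 & $X^{18}-2X^{11}-2X^7+1$\\
22 & 1.13071 & $X^{22}-2X^{13}-2X^9+1$\\
26 & 1.10869 & $X^{26}-2X^{15}-2X^{11}+1$\\
\hline
\end{tabular}
\smallskip
\end{center}
If $N\ge5$ and $N\ne6$, then exactly two $N$-braids have dilatation $\delta_N$, up to conjugacy, mirror image and multiplication by full twists. They are obtained from $\phi_{p,q}$ by taking one or the other of its two fixed points as the boundary of the disc.
\end{Theorem}

\begin{Corollary}\label{cor:sphere}
For $N\ge5$, the minimum dilatation on the sphere with $N$ punctures is $\delta_N$. For $g\ge2$, the minimum dilatation of a hyperelliptic pseudo-Anosov map in genus $g$ is $\delta_{2g+2}$.
\end{Corollary}

Both statements follow from a classification of all maps of the sphere with small dilatation.

\begin{Theorem}\label{theo:gap}
Let $f$ be a pseudo-Anosov homeomorphism of the sphere with dilatation $\lambda$. Choose two fixed points of $f$, with $p\le q$ prongs, and let $n$ be the number of other one-pronged points. Suppose that
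\[
\lambda^n\le16.8,\qquad\text{or that}\qquad n=10\ \text{ and }\ \lambda^n\le19.2 .
\]
Then $\gcd(p,q)=1$ and $n=p+q$, and $f$ is conjugate to $\phi_{p,q}$ by a homeomorphism, possibly reversing orientation, that matches the two fixed points.
\end{Theorem}

Our starting point is due to Tsang and Zeng. The partition of Section~\ref{sec:partition} is a version of their floral train tracks, which refine a construction of Hironaka and Tsang~\cite{HT}, and the doubling of cycles near one-pronged points is their observation. Lemma~\ref{lm:clique} is a probabilistic form of McMullen's clique polynomial estimates~\cite{McMullen}, and Section~\ref{sec:none} uses reciprocity on the orientating double cover as in~\cite{LT}. The main new ingredient is the argument of Section~\ref{sec:many}, which measures lengths along the separatrices of a fixed point. It is close in spirit to the entropy bounds for homoclinic tangles in~\cite{RomKedar,Collins}. Boissy and Lanneau~\cite{BL} mention recent progress by Guo on punctured discs. We have not seen that work, and it may contain some of the six values above.

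Section~\ref{sec:prelim} sets up the tools and outlines the proof. Theorem~\ref{theo:gap} is proved in Sections~\ref{sec:none}--\ref{sec:many} and applied to braids in Section~\ref{sec:disc}. Two numerical estimates are checked in an appendix. We do not claim that $16.8$ is optimal. It is too small to reach $N=3,4,6$, and for these three values we quote~\cite{SKL,LT}. The remaining values do not depend on the lower bounds of~\cite{LT} or~\cite{TZ}.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{FLP} for the theory of pseudo-Anosov homeomorphisms.

\subsection{Braids and poles}

Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of the sphere, with one-pronged singularities allowed. A regular point has two prongs. In the flat metric given by the foliations, $f$ multiplies unstable lengths by $\lambda$ and divides stable lengths by $\lambda$. The map $f$ is mixing, every separatrix of a periodic point is dense, and no leaf contains two periodic points.

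A pseudo-Anosov $N$-braid gives such a map once the boundary of the disc is collapsed to a fixed point. Every one-pronged point is then this point or one of the $N$ punctures.

A fixed point has Lefschetz index at most $1$, so $f$ has at least two fixed points. We choose two of them, $o$ and $\infty$, with $p\le q$ prongs, and call them the \emph{poles}. Away from the poles, let $n$ be the number of one-pronged points, and let $Z$ be the set of points $z$ with $k_z\ge3$ prongs. These are the \emph{extra singularities}. For $Y\subset Z$ put $\kappa(Y)=\sum_{z\in Y}(k_z-2)$, and let $m=|Z|$ and $s=\kappa(Z)\ge m$. The Euler--Poincar\'e formula reads
\[
n=p+q+s .
\]
We write
\[
u=\lambda^{-p},\qquad v=\lambda^{-q},\qquad \sigma=\lambda^{-s},\qquad w=\lambda^{-n}=uv\sigma .
\]

\begin{Convention}
Until the end of Section~\ref{sec:many} we assume that $\lambda^n\le19.2$. Thus
\[
w>0.05208,\qquad w^{1/2}>0.228,\qquad w^{1/3}>0.3734,\qquad w^{1/4}>0.4777 .
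\]
\end{Convention}

\subsection{A Markov partition}\label{sec:partition}

Let $\Sigma_0$ be the union of the initial segments of length $1$ of the stable separatrices of $o$. Follow each unstable separatrix of $\infty$ until it first meets $\Sigma_0$. These segments are the \emph{legs} of $\infty$. Prolong each segment of $\Sigma_0$ until it first meets the interior of a leg. This gives $p$ \emph{spokes}. Their far ends are the \emph{tips}, and their union is $\Sigma$. Finally, the \emph{legs} of a point $z\in Z$ are its unstable separatrices, followed until they first meet $\Sigma$. No leg ends at $o$ or at a tip.

Since $f(\Sigma_0)\subset\Sigma_0$, the preimage of a leg of $\infty$ is contained in a leg. It follows that $f(\Sigma)\subset\Sigma$, and then that the preimage of any leg is contained in a leg. In particular, if $\ell$ is a leg of a point of $Z$ and the endpoint of $f^{-i}(\ell)$ lies in $\Sigma$, then $f^{-i}(\ell)$ is again a leg.

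Cutting the sphere along $\Sigma$ gives a disc. The tips divide its boundary into $p$ arcs, the \emph{gates}. Each gate passes once through $o$, and we parametrize it by signed distance to $o$. The map $f$ sends each gate into a gate.

The spokes and the legs of $\infty$ form a connected graph with $p+q$ complementary discs, the \emph{cells}. They have $2(p+q)$ right-angled corners in all. Every cell has both stable and unstable sides, so it has exactly one of each, and its stable side lies in a single gate. We say that the cell, and everything in it, is \emph{attached} to that gate. Thus \emph{all the legs of a point of $Z$ end on the same gate}.

The legs of $Z$ cut the cells into $n+m$ \emph{faces}. By the Gauss--Bonnet formula, a face is either a rectangle or a \emph{bigon}, that is, the quotient of a rectangle by the half-turn about its centre. The centre of a bigon is a one-pronged point, so there are $n$ bigons and $m$ rectangles. The stable sides of a face $R$ are its \emph{ends}, and their common length is its \emph{width} $|R|$. If a cell contains a point of $Z$, then each of its faces has a point of $Z$ on its boundary, and some of these faces are bigons.

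\subsection{The transition graph}

Let $R'$ be a face and $j\ge1$. The ends of $f^j(R')$ lie in $\Sigma$, and its interior misses the legs and $f^j(\Sigma)$. Hence $\Sigma$ cuts $f^j(R')$ into pieces, the \emph{$j$-strips}, each of which runs through the whole length of a face. Their ends have length $\lambda^{-j}|R'|$, and every face is tiled by $j$-strips. In a bigon, the \emph{central} $j$-strip contains the one-pronged point and has one end. The others go around it, and have two ends placed symmetrically about the midpoint of the end of the bigon.

\begin{Lemma}\label{lm:central}
If $j\le n/2$, the central $j$-strip of a bigon occupies at least the fraction $w$ of its width.
\end{Lemma}

\begin{proof}
Let $i$ be the least multiple of the period of the one-pronged point with $i\ge j$. Then $i\le n$. The central $i$-strip is cut from the image of the bigon itself, so it occupies the fraction $\lambda^{-i}\ge w$. It lies inside the central $j$-strip.
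\end{proof}

Let $\Gamma$ be the directed graph whose vertices are the faces, with an edge from $R$ to $R'$ for each $1$-strip of $f(R')$ in $R$. The edge has \emph{weight} $2$ if $R$ is a bigon and the strip is not central, and weight $1$ otherwise. Its \emph{probability} is its weight times $|R'|/(\lambda|R|)$, which is the fraction of $R$ that the strip occupies. The probabilities of the edges leaving a vertex add up to $1$. The weighted adjacency matrix $A$ is primitive, because $f$ is mixing, and its leading eigenvalue is $\lambda$.

Weights and probabilities are multiplied along paths. The $j$-strips that follow a given path from $R$ occupy a fraction of $R$ equal to the probability of the path. By a \emph{cycle} we mean a simple closed path. A cycle $\gamma$ of length $|\gamma|$ has probability
\[
\pi(\gamma)=\wt(\gamma)\,\lambda^{-|\gamma|}.
\]
The central edges permute the bigons and form the \emph{central cycles}. A cycle is \emph{doubled} if its weight is at least $2$. Every cycle is central, or doubled, or visits only rectangles.

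\subsection{Cycles coming from singularities}

Consider the sectors between consecutive spokes at $o$, and between consecutive legs at the points of $Z\cup\{\infty\}$. Each sector lies in a face and in a $1$-strip, so each $f$-orbit of sectors traces a closed path in $\Gamma$. Different sectors at the same pole lie in different cells. So we obtain disjoint \emph{$o$-cycles} of equal lengths and total length $p$, and disjoint \emph{$\infty$-cycles} of equal lengths and total length $q$. Together they are the \emph{pole cycles}. The other closed paths are the \emph{$Z$-paths}. Each has length at most $\sum k_z\le3s$.

\begin{Lemma}\label{lm:pole}
\begin{enumerate}
\item No pole cycle is central, and no cycle made of edges of $Z$-paths is central.
\item If a doubled $o$-cycle $\gamma$ is also an $\infty$-cycle, or if some $Z$-path is a power of $\gamma$, then $\wt(\gamma)\ge4$.
\end{enumerate}
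\end{Lemma}

\begin{proof}
A sector at a point of $Z\cup\{\infty\}$ gives a strip that touches an unstable side of its face. If this strip is central it has probability $1$, and the edges of a central cycle cannot all have probability $1$.

Now let $\gamma$ be an $o$-cycle of length $P$ through a bigon $R$, and consider the strip of $f^P(R)$ containing the sector at $o$. If it were central, it would be all of $f^P(R)$, which would then be a proper part of $R$. This is impossible, since $f$ preserves area, and (1) follows.

So this strip occupies the fraction $2\lambda^{-P}$ of $R$. It does not touch the unstable side, because one of its ends is the end of $R$ contracted towards the interior point $o$. In the situation of (2), some strip that follows $\gamma$ does touch that side. Hence $\wt(\gamma)>2$, and weights are powers of $2$.
\end{proof}

\subsection{An inequality}

Let each vertex of $\Gamma$ choose one outgoing edge at random, independently, according to the probabilities. A cycle $\gamma$ is then chosen with probability $\pi(\gamma)$. A \emph{clique} is a set $\mathcal C$ of cycles any two of which share a vertex. We put $\pi(\mathcal C)=\sum_{\gamma\in\mathcal C}\pi(\gamma)$.

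\begin{Lemma}\label{lm:clique}
Let $\mathcal C_1,\dots,\mathcal C_r$ be cliques, no two of which contain the same cycle. Then $\pi(\mathcal C_i)\le1$, and the probability that none of their cycles is chosen is at most $\prod(1-\pi(\mathcal C_i))$. If all these cycles are doubled, then
\[
w\le\prod_{i}\bigl(1-\pi(\mathcal C_i)\bigr).
\]
\end{Lemma}

\begin{proof}
Two different cycles that share a vertex cannot both be chosen, and a cycle is independent of all the cycles disjoint from it. Let $E$ be the event that no cycle of a given family is chosen. For $\gamma$ outside the family, it follows that $E$ holds and $\gamma$ is chosen with probability at least $\pi(\gamma)\Pr(E)$. Summing over a clique and using induction on $r$ gives the first claim. With probability $w$ every bigon chooses its central edge, and then no doubled cycle is chosen.
\end{proof}

We often combine this with the Cauchy--Schwarz inequality, in the following form. If $0\le x\le C$ and $0\le y\le 1$, then
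\begin{equation}\label{eq:CS}
w\le(C-x)(1-y)\quad\Longrightarrow\quad \sqrt w+\sqrt{xy}\le\sqrt C .
\end{equation}
Since $w+2w^{1/4}>1$, Lemma~\ref{lm:clique} also gives:

\begin{Corollary}\label{cor:long}
Every doubled cycle has length greater than $n/4$.
\end{Corollary}

\subsection{Outline of the proof of Theorem~\ref{theo:gap}}

We sort the strata by the number $m$ of extra singularities.
\begin{enumerate}
\item If $m=0$, reciprocity determines the characteristic polynomial of $A$, and then the map $f$ itself (Section~\ref{sec:none}).
\item If $0<m<p$, the pole cycles are doubled, and a $Z$-path supplies one more cycle than Lemma~\ref{lm:clique} allows (Section~\ref{sec:few}).
\item If $m\ge p$, then $p\le n/3$, so the first return of $f$ to a spoke contracts it only weakly. This leaves too little room on the spokes for the image of the face at $o$ (Section~\ref{sec:many}).
\end{enumerate}

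\section{Strata with no extra singularity}\label{sec:none}

In this section $m=0$. Then $n=p+q$ and $w=uv$. All faces are bigons, and all pole cycles are doubled.

\begin{Lemma}\label{lm:two}
There is only one $o$-cycle and only one $\infty$-cycle.
\end{Lemma}

\begin{proof}
Let $n_1,\dots,n_r$ be the lengths of the $o$-cycles and of the $\infty$-cycles. Their sum is $n$. Lemma~\ref{lm:clique} gives $w\le\prod(1-2\lambda^{-n_i})$. This remains true if two of the cycles coincide, by Lemma~\ref{lm:pole}(2) and the inequality $1-4x\le(1-2x)^2$. The inequality of arithmetic and geometric means now gives $w^{1/r}\le1-2w^{1/r}$. So $w\le3^{-r}$ and $r=2$.
\end{proof}

\begin{Lemma}\label{lm:alllong}
Every cycle has length greater than $n/4$.
\end{Lemma}

\begin{proof}
By Corollary~\ref{cor:long} we need only exclude a central cycle $W$ of length at most $n/4$. Put $y=\pi(W)>0.4777$. A doubled cycle is longer than $W$, so it visits a vertex outside $W$. It must then use an edge of weight $2$ that starts outside $W$, for otherwise it would follow another central cycle for ever. If it meets $W$, it also leaves $W$ by an edge of weight $2$, so its weight is at least $4$.

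Consider the event that all vertices outside $W$ choose their central edges and $W$ is not chosen. It has probability $(1-y)w/y$, and it excludes $W$ and all doubled cycles.

Suppose that a pole cycle meets $W$, say the $o$-cycle (the other case is symmetric). Then $y+4u\le1$. So $u\ne\sqrt w$, and the two pole cycles are different. Lemma~\ref{lm:clique} gives $(1-y)w\le(1-y-4u)(1-2v)$. By~\eqref{eq:CS} we get $\sqrt w+\sqrt{8w/(1-y)}\le1$, but the left side exceeds $1.1$.

So the pole cycles miss $W$. Their total length is $n$, so they meet each other. They form a clique of probability at least $2u+2v\ge4\sqrt w>0.912$, by Lemma~\ref{lm:pole}(2) if they coincide. Since $\Gamma$ is strongly connected, some cycle other than $W$ meets $W$. Its probability is at least $4w>0.208$. Lemma~\ref{lm:clique} gives
\[
w\le0.088\,y\Bigl(1-\frac{0.208}{1-y}\Bigr)\le0.088\,\bigl(1-\sqrt{0.208}\bigr)^2<0.03,
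\]
a contradiction.
\end{proof}

Blow up the poles to obtain an annulus $\Ann$. Let $\widehat\Ann$ be its orientating double cover, and let $\hat f$ be the lift of $f$ that preserves the orientation of the unstable foliation. Each bigon lifts to a rectangle, and the middle unstable segment of this rectangle is an oriented arc. Extended along the spokes, these $n$ arcs form a basis of the first homology of $\widehat\Ann$ relative to the boundary over $o$. In this basis $\hat f$ acts by the matrix $A$.

\begin{Proposition}\label{prop:poly}
We have $\det(I-XA)=1-2X^p-2X^q+X^n$, and $\gcd(p,q)=1$.
\end{Proposition}

\begin{proof}
Put $Q(X)=\det(I-XA)$. The eigenvalues of $A$ are those of $\hat f$ on the homology of the closed double cover, together with one eigenvalue $\pm1$ for each pole with an even number of prongs. By Lemma~\ref{lm:two}, $f$ rotates such a pole by an odd number of prongs. At a preimage of the pole the prongs are alternately incoming and outgoing, so $\hat f$ exchanges the two preimages, and the eigenvalue is $-1$. The action on the closed cover is symplectic. Hence $Q$ is palindromic of degree $n$.

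Recall that
\begin{equation}\label{eq:expand}
Q(X)=\sum\ \prod_i\bigl(-\wt(\gamma_i)X^{|\gamma_i|}\bigr),
\end{equation}
where the sum is over all sets $\{\gamma_i\}$ of disjoint cycles. By Lemma~\ref{lm:alllong}, only single cycles contribute in degrees $1$ to $n/2$. If $N_i$ is the total weight of the cycles of length $i$, then
\[
Q(X)=1-\sum_{i<n/2}N_i(X^i+X^{n-i})-N_{n/2}X^{n/2}+X^n .
\]
The pole cycles give $N_p\ge2$ if $p<q$, and $N_{n/2}\ge4$ if $p=q$. Any further weight would give
\[
0=Q(1/\lambda)\le1-2u-2v-\sqrt w+w\le1-5\sqrt w+w<0 .
\]
This proves the formula. Since $A$ is primitive, $Q$ is not a polynomial in $X^d$ with $d>1$. So $\gcd(p,q)=1$.
\end{proof}

To identify $f$ we use the following result, for which see~\cite{Fried} and~\cite[Expos\'e~14]{FLP}.

\begin{NoNumberTheorem}[Fried]
Consider the suspension flow of a pseudo-Anosov map. Let $\xi$ be an integral cohomology class that is positive on every nonzero element of the closed cone spanned by the periodic orbits. Then $\xi$ is dual to a cross-section, which is unique up to sliding along the flow and has a pseudo-Anosov first return map.
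\end{NoNumberTheorem}

\begin{Proposition}\label{prop:unique}
The map $f$ is conjugate to $\phi_{p,q}$ by a homeomorphism that matches the poles.
\end{Proposition}

\begin{proof}
We first list the cycles. By the last proof, every cycle of length at most $n/2$ is a pole cycle. If $p<q$, let $i\le q$ be the least length of a cycle other than the $o$-cycle. The coefficient of $X^i$ in~\eqref{eq:expand} is nonzero, so $i=q$, and the $\infty$-cycle is the only cycle of this length. Thus, whether or not $p<q$, a set of two or more disjoint cycles has total length at least $n$. Comparing coefficients, we see that all cycles other than the pole cycles have length $n$. The coefficient of $X^n$ is $+1$. So the pole cycles are disjoint and have weight $2$, and the cycles of length $n$ have total weight $3$.

The mapping torus $M$ of $f$ on $\Ann$ is homeomorphic to $T^2\times[0,1]$. Put $H=H_1(M;\Z)\cong\Z^2$. Lifting $f$ and the faces to the universal cover of $\Ann$ labels the edges of $\Gamma$ by elements of $H$, so that a closed path has the class of the closed orbits that it codes. Let $\alpha$ and $\beta$ be the classes of the pole cycles. They are also the classes of the closed orbits on the two boundary tori.

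Let $A_H$ be the labelled matrix, with entries in $\Z[H]$. Up to a monomial, it represents $\hat f$ on the relative homology of the infinite cyclic cover of $\widehat\Ann$, which is a free module on the lifted arcs. So $\det A_H$ is a unit of $\Z[H]$. But
\[
\pm\det A_H=4X^{\alpha+\beta}-\sum_{|\gamma|=n}\wt(\gamma)X^{[\gamma]} .
\]
Hence every cycle of length $n$ has class $\alpha+\beta$, and
\begin{equation}\label{eq:twovar}
\det(I-A_H)=1-2X^\alpha-2X^\beta+X^{\alpha+\beta}.
\end{equation}
All periodic orbits therefore lie in the cone spanned by $\alpha$ and $\beta$. Moreover $\alpha$ and $\beta$ generate $H$. Otherwise the lift of $\Gamma$ to some connected finite cover of $M$ would be disconnected, although the lifted flow is transitive.

Apply Fried's theorem to the class $\xi$ with $\xi(\alpha)=\xi(\beta)=1$. The cross-section is an annulus. Its return map has one prong at each boundary circle and $\xi(\alpha+\beta)=2$ one-pronged points inside. By~\eqref{eq:twovar} its dilatation is $2+\sqrt3$. So it is the map of the sphere $T^2/\pm1$ induced by a matrix of trace $4$ in $\mathrm{SL}_2(\Z)$, with $o$ at the origin and $\infty$ at the only other fixed one-pronged point. All such matrices are conjugate in $\mathrm{GL}_2(\Z)$, because $\Z[\sqrt3]$ is a principal ideal domain.

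Thus the flow on $M$, with its boundary tori labelled, does not depend on $f$. The map $f$ is its return map for the class that takes the values $p$ and $q$ on $\alpha$ and $\beta$. The same reasoning applies to $\phi_{p,q}$, which has the same $p$, $q$ and $\lambda$. So the two maps are conjugate.
\end{proof}

\section{Strata with few extra singularities}\label{sec:few}

\begin{Proposition}\label{prop:few}
If $m>0$, then $m\ge p$.
\end{Proposition}

The proposition follows from the next lemma, which we prove afterwards.

\begin{Lemma}\label{lm:few}
If $m>0$, some pole cycle visits only rectangles.
\end{Lemma}

\begin{proof}[Proof of the proposition]
Let $P\le m$ be the length of such a cycle. If it is the only cycle of its pole, then $P\ge p$ and we are done. Otherwise its pole has at least $2P$ prongs. If $P\ge p$ we are again done. If $P<p$, then $n\ge p+q+P>4P$. By Corollary~\ref{cor:long}, no cycle of this pole is doubled. All of them then visit only rectangles, and they are disjoint, so $m\ge p$.
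\end{proof}

\begin{proof}[Proof of the lemma]
Assume that all pole cycles are doubled. An $o$-cycle then has probability at least $2u$, and an $\infty$-cycle at least $2v$.

Suppose first that an $o$-cycle meets an $\infty$-cycle. Lemmas~\ref{lm:pole}(2) and~\ref{lm:clique} give
\[
w\le1-2u-2v\le1-4\sqrt{w/\sigma},
\]
so $\sigma>0.9$. Some $Z$-path visits a bigon. Splitting it into cycles and using Lemma~\ref{lm:pole}(1), we find a doubled cycle of length at most $3s$. Its probability is at least $2\sigma^3>1$, which is absurd.

So the pole cycles are disjoint, and they cover $p+q$ faces. Fewer than $p+q$ cells are free of points of $Z$, and each such cell is a single face. Hence some pole cycle $\gamma_0$ meets a $Z$-path $\zeta$. The estimates below are symmetric in $u$ and $v$, so we write them as if $\gamma_0$ were an $o$-cycle. Let $\gamma_1$ be a cycle of the other pole.

If $\zeta$ is a power of $\gamma_0$, then $\gamma_0$ visits a bigon whose unstable side contains a point of $Z$. So $\gamma_0$ really is an $o$-cycle, and Lemma~\ref{lm:pole}(2) gives $\pi(\gamma_0)\ge2u+2\sigma^3$. Otherwise one of the cycles into which $\zeta$ splits is a cycle $\gamma\ne\gamma_0$ that meets $\gamma_0$. It is not central and is not $\gamma_1$. If it is doubled, then $\pi(\gamma)\ge2\sigma^3$.

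In both of these cases Lemma~\ref{lm:clique} gives $w\le(1-2\sigma^3-2u)(1-2v)$. By~\eqref{eq:CS},
\[
\bigl(1+2/\sqrt\sigma\bigr)^2\le(1-2\sigma^3)/w\le19.2\,(1-2\sigma^3).
\]
This contradicts estimate~\eqref{eq:A1} of the appendix.

It remains to treat the case where $\gamma$ visits only rectangles. Then $\pi(\gamma)\ge\lambda^{-m}\ge\sigma$. With probability $w(1-\pi(\gamma))$, all bigons choose their central edges and $\gamma$ is not chosen. Therefore
\[
w\bigl(1-\pi(\gamma)\bigr)\le\bigl(1-\pi(\gamma)-2u\bigr)(1-2v).
\]
Since $\dfrac{uv}{1-\pi(\gamma)}\ge\dfrac{w}{\sigma(1-\sigma)}\ge4w$, we get $5\sqrt w\le1$ from~\eqref{eq:CS}. This is false.
\end{proof}

\section{Strata with many extra singularities}\label{sec:many}

We now assume the hypothesis of Theorem~\ref{theo:gap} and $m\ge p$, and we derive a contradiction. We have
\[
n\ge3p,\qquad u\ge w^{1/3}>0.3734,\qquad v\le u,\qquad\sigma\le u .
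\]
We will twice use the following fact about the plane. Two disjoint arcs that avoid a tree, except at their endpoints, cannot have linked endpoints on one side of one of its edges.

\subsection{The face at a pole}

Let $P$ be the length of the $o$-cycles, and put $F=f^P$ and $\theta=\lambda^{-P}$. Then $F$ maps each gate into itself by $y\mapsto\theta y$. Fix a gate $G$, and let $R$ be the face that contains its sector at $o$. We orient $G$ so that one of the following holds.
\begin{itemize}
\item $R$ is a bigon with end $[-a,e]$, where $0<a<e$. (The midpoint of the end is not $o$, since it lies on the leaf of the one-pronged point.)
\item $R$ is a rectangle with ends $[-a,c]$ and $[b,e]$, where $a>0$ and $0<c<b$. Its width is $d=a+c=e-b$. Its side from $c$ to $b$ consists of two legs of a point $z\in Z$. These legs cut off a closed disc with base $[c,b]$, the \emph{island}. All legs of the points of $Z$ in the island end in $[c,b]$.
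\end{itemize}
In both cases the unstable side from $-a$ to $e$ is the \emph{outer side}, and we put
\[
\tau=a/e .
\]

The \emph{first strip} of $F(R)$ is the one that contains the sector at $o$, and it lies in $R$. If $R$ is a rectangle, the \emph{last strip} of $F(R)$ is the one with end $[\theta b,\theta e]$. Since $0<\theta b<b$, there are two possibilities. We say that $R$ is of \emph{type I} if the last strip lies in $R$, so that $\theta e\le c$. It is of \emph{type II} if the last strip lies in the island, so that $c\le\theta b$.

\begin{Lemma}\label{lm:room}
\begin{enumerate}
\item If $R$ is a bigon, then $2\theta+\tau+w(1+\tau)\le1$.
\item If $R$ is of type I, then $2\theta+\tau<1$.
\item If $R$ is of type II, then $2\theta d\le(1-\theta)b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We saw in Lemma~\ref{lm:pole} that the first strip is not central. So its end $[-\theta a,\theta e]$ lies below the end of the central $P$-strip. By Lemma~\ref{lm:central}, $\theta e\le\frac12(e-a)-\frac12w(e+a)$.

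(2) We have $e=b+c+a>2c+a\ge2\theta e+a$.

(3) The other end of the last strip is an interval of length $\theta d$ in $[c,b]$. It crosses the interior of $F(R)$, so it avoids $F(\Sigma)\supset[0,\theta e]$. Hence $\theta e+\theta d\le b$.
\end{proof}

A short leg forces many singularities, because its preimages climb up the spokes one step at a time. The next lemma applies this idea to the leg that ends at $c$.

\begin{Lemma}\label{lm:inner}
Let $R$ be of type II. There is a set $Y=\{z,f^{-1}z,\dots,f^{-i_0}z\}$ with the following properties. The point $f^{-i}z$ is attached to $f^{-i}G$ for $0\le i\le i_0$, and it lies in the island when $P$ divides $i$. We have $\kappa:=\kappa(Y)\ge P$. With $x=\theta\lambda^{-\kappa}$, one of the following holds:
\begin{enumerate}
\item $c\ge xe$;
\item $z$ has period $P$, its legs end at $c,\ c/\theta,\ \dots,\ c/\theta^{k_z-1}=b$, and $c=xb$.
\end{enumerate}
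In particular $c\ge xb$.
\end{Lemma}

\begin{proof}
Let $\ell$ be the leg that ends at $c$, and let $J\ge2$ be the largest integer with $c/\theta^{J-1}\le b$. Put $i_0=(J-1)P$. Then $f^{-i}(\ell)$ is a leg for $0\le i\le i_0$, which gives the first assertions. No leg ends in the interval $(b,e)$ of $G$, so $c\ge\theta^Je$. Hence (1) holds whenever $\kappa\ge(J-1)P$. This is the case if the $i_0+1$ points $f^{-i}z$ are distinct.

Otherwise $z$ has period $r\le i_0$, and $\kappa=(k_z-2)r$. Since $z$ has legs ending on $G$ and on $f^{-r}G$, the period $r$ is a multiple of $P$. Suppose that $r\ge2P$. Then $i_0\le r$, for otherwise the arcs $\ell\cup f^{-r}\ell$ and $f^{-P}\ell\cup f^{-r-P}\ell$ would be disjoint and have linked endpoints. So $\kappa\ge(J-1)P$. Suppose that $r=P$. Then $\ell,F^{-1}\ell,\dots,F^{-(J-1)}\ell$ are different legs of $z$, so $J\le k_z$. If $J<k_z$, we again have $\kappa\ge(J-1)P$. If $J=k_z$, these are all the legs of $z$, and (2) holds.
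\end{proof}

\begin{Corollary}
There is only one $o$-cycle, so $P=p$ and $\theta=u$.
\end{Corollary}

\begin{proof}
Otherwise $n\ge6P$ and $\theta>0.61$. By Lemma~\ref{lm:room}, $R$ is of type II for every gate. Two gates in different orbits give disjoint sets $Y$, so we may assume that $\kappa\le s/2$. Then $2P+\kappa\le n/2$, and
\[
0.39>1-\theta\ge2\theta d/b>2\theta x\ge2\sqrt w>0.45 . \qedhere
\]
\end{proof}

\subsection{The outer side}

The map $f$ now permutes the spokes cyclically, sending each into the next. So every spoke has length at least $ue$. Let $S$ be the half-open segment $[0,e)$ of $\Sigma$, and let $j\ge1$ be the least integer such that the interior of $f^j(R)$ meets $S$. The first strip of $F(R)$ shows that $j\le p$. Put
\[
t=\lambda^{-j}\ge u,\qquad\rho=u/t\le1 .
\]

Suppose that the outer side contains a point $z'\in Z$, and let $\ell'$ be the leg of $z'$ that ends at $-a$. Let $T$ be the largest integer such that $f^{-i}(\ell')$ is a leg for $0\le i<T$, and put $Y'=\{f^{-i}z':0\le i<T\}$. If there is no such $z'$, put $Y'=\emptyset$. In both cases let $\kappa'=\kappa(Y')$. A point of $Y'$ that is attached to $G$ has a leg ending on the negative half of $G$, so it is not in the island.

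\begin{Lemma}\label{lm:outer}
The gate $G$ can be chosen so that one of the following holds:
\begin{enumerate}
\item[(i)] $\tau\ge v$;
\item[(ii)] the outer side contains a point of $Z$, and $\tau\ge u\lambda^{-\kappa'}$;
\item[(iii)] $j<p$, the outer side contains $\infty$, and $\tau\ge\rho v$;
\item[(iv)] $j<p$, the outer side contains a point of $Z$, $\kappa'\ge p$, and $\tau\ge\rho u\lambda^{-\kappa'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $-a$ is a tip for some gate, then $\tau\ge u\ge v$. So assume that, for every gate, $-a$ is the endpoint of a leg $\ell'$. If $\ell'$ is a leg of $\infty$, then $f^{-q}(\ell')$ is a proper initial segment of $\ell'$. Therefore
\begin{equation}\label{eq:return}
\text{the interior of $\ell'$ meets a stable separatrix of $o$ at distance $\lambda^qa$ from $o$.}
\end{equation}

Suppose first that for no gate does the outer side contain the whole of $\ell'$. Then each outer side runs along a leg of $\infty$, from a tip $e$ to the endpoint of that leg. Two gates cannot use the same tip, since their outer sides would leave it in opposite directions along one leg. There are $p$ gates and $p$ tips, so for some gate $e$ is the tip of a shortest spoke. The point in~\eqref{eq:return} is a tip or lies outside $\Sigma$. Hence $\lambda^qa\ge e$, which is (i).

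Now choose a gate whose outer side contains $\ell'$. Let $\Sigma^*$ be the union of $\Sigma$, with its tips removed, and the segments $f^{-i}(S)$ for $0<i<j$. Then $f(\Sigma^*)\subset\Sigma^*$. The set $\Sigma^*$ contains $f^i(S)$ for $-j<i\le p-j$, so it contains all points of the stable separatrices at distance less than $\rho e$ from $o$. It is open in these separatrices and misses the interior of $R$. Therefore it misses the interior of the outer side, and hence the interior of $f^{-i}(\ell')$ for all $i\ge0$.

If $\ell'$ is a leg of $\infty$, then~\eqref{eq:return} gives $\lambda^qa\ge\rho e$. This is (i) or (iii).

Let $\ell'$ be a leg of $z'\in Z$. The endpoint of $f^{-T}(\ell')$ is outside $\Sigma$, so $\lambda^Ta>ue$. If the $T$ points $f^{-i}z'$ are distinct, then $T\le\kappa'$ and (ii) holds. Otherwise, as in Lemma~\ref{lm:inner}, the period $r$ of $z'$ is a multiple of $p$, and $\kappa'=(k_{z'}-2)r\ge p$. We claim that $\lambda^{\kappa'+p}a\ge\rho e$, which gives (ii) or (iv).

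If the claim fails, each segment $f^{-i}(\ell')$ with $0\le i\le\kappa'+p$ first meets $\Sigma^*$ at its endpoint. When $p$ divides $i$, it arrives on the same side of the same separatrix as $\ell'$, at distance $\lambda^ia$. If $r\ge2p$, the values $i=0,r$ and $i=p,r+p$ give two disjoint arcs with linked endpoints. If $r=p$, the values $i=0,p,\dots,(k_{z'}-1)p$ show that all the unstable separatrices of $z'$ first meet $\Sigma^*$ on that side. But one of them follows the outer side and first meets $\Sigma^*$ at $e$, on the positive half of $G$. Both cases are impossible.
\end{proof}

We fix such a gate, and record what happens when $j<p$. In that case $f^j(R)$ has a strip in $R$ or in the island. The ends of $f^j(R)$ lie on a gate other than $G$, so the ends of this strip cross the interior of $f^j(R)$. They therefore avoid
\begin{equation}\label{eq:avoid}
f^j(\Sigma)\supset F(\Sigma)\supset[-ua,ue].
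\end{equation}
The first and last strips of $F(R)$ each have an end in $[-ua,ue]$. So \emph{a strip of $f^j(R)$ attached to $G$ overlaps neither of them.}

\subsection{Bigons and rectangles of type I}

Suppose that $R$ is a bigon or is of type I. We first show that $j=p$. Assume that $j<p$. The first strip of $F(R)$, together with the last one in type I, occupies the fraction $2u$ of $R$. A strip of $f^j(R)$ in $R$ would occupy at least $t>u$ more, but $3u>1$. A strip in the island would give $b-c\ge2td>2uc$. Then $e>b+c>2(1+u)c\ge2u(1+u)e$, but $2u(1+u)>1$.

So $j=p$, and (i) or (ii) holds. In case (i) we have $w=uv\sigma\le u^2\tau$.

The same bound holds in case (ii) when $R$ is of type I. Indeed, let $B$ be the union of $R$ and the island. For $0<i<p$, the set $f^i(R)$ misses the interior of $B$, which contains $z$. Since $z$ and $z'$ lie in $R$, the point $z$ differs from $f^iz$ and from $f^iz'$. Also $z\notin Y'$. Hence $z,f^{-1}z,\dots,f^{-(p-1)}z$ are $p$ distinct points outside $Y'$. So $s\ge p+\kappa'$, and $w\le u^2v\lambda^{-\kappa'}\le u^2\tau$.

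In these cases Lemma~\ref{lm:room} gives $w\le u^2(1-2u)\le1/27$, a contradiction.

There remains case (ii) for a bigon. Here $w\le uv\lambda^{-\kappa'}\le u\tau$, so Lemma~\ref{lm:room}(1) gives
\[
2u+w+\frac{w(1+w)}{u}\le1 .
\]
In our range the left side increases with $u$ and with $w$. If $\lambda^n\le16.8$, then $w\ge1/16.8$ and $u>0.39$, and the left side exceeds $1.001$. If $n=10$, then $p\le3$, so $w>0.052$ and $u>0.412$, and the left side exceeds $1.008$. Both are contradictions. This is the only place where $\lambda^n\le19.2$ alone is not enough.

\subsection{Rectangles of type II}

The sets $Y$ and $Y'$ are disjoint. Indeed, suppose that $f^{-i}z=f^{-i'}z'$ with $0\le i\le i_0$ and $0\le i'<T$. Comparing gates gives $i\equiv i'\pmod p$. If $i\le i'$ then $z\in Y'$, and if $i>i'$ then $z'$ lies in the island. Both are false. So $s\ge\kappa+\kappa'$ and $w\le xv\lambda^{-\kappa'}$. By Lemma~\ref{lm:outer},
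\begin{equation}\label{eq:wxt}
w\le x\tau\ \text{ in cases (i) and (ii)},\qquad w\le x\tau/\rho\ \text{ in cases (iii) and (iv)}.
\end{equation}
Since $a=d-c$ and $c\ge xb$, any bound $d/b\le\Omega$ implies
\begin{equation}\label{eq:Omega}
\tau\le\frac{\Omega-x}{1+\Omega},\qquad x\tau\le\frac{\Omega^2}{4(1+\Omega)} .
\end{equation}
By Lemma~\ref{lm:room}(3) we may always take $\Omega=(1-u)/(2u)$. Equivalently, $d/e\le(1-u)/(1+u)$.

\subsubsection{The cases \textup{(iii)} and \textup{(iv)}}

Suppose that $f^j(R)$ has a strip in the island. Its two ends have length $td$. They lie in $[ue,b]$ by~\eqref{eq:avoid}, and they do not overlap the other end of the last strip of $F(R)$. So $ue+ud+2td\le b$, and we may take $\Omega=(1-u)/(2u+2t)$. By~\eqref{eq:wxt} and~\eqref{eq:Omega},
\[
w\le\frac{t(1-u)^2}{8u(u+t)(1+u+2t)}\le\frac{(1-u)^2}{8u(1+5u)}<0.046,
\]
a contradiction.

So $f^j(R)$ has a strip in $R$. Since $c<ue$, its end in $[-a,c]$ lies on the negative half of $G$, by~\eqref{eq:avoid}. Its other end lies on the positive half.

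In case (iii), $R$ is the only face attached to $G$ that meets both halves of $G$. In the universal cover of the sphere minus the poles, the gates are ordered like the integers, and crossing a spoke leads to a neighbouring gate. A lift of $f^j(R)$ starts and ends at one and the same gate, which is not a lift of $G$. It passes across a lift of $G$ in one direction, so it must pass back. Thus $f^j(R)$ has two strips in $R$. Counting the first strip of $F(R)$ too, we get $u+2t\le1$, contrary to $t>u>1/3$.

In case (iv) we have $s\ge\kappa+\kappa'\ge2p$, so $n\ge4p$ and $u>0.4777$. The set $f^j(\Sigma)$ covers a length at least $tue$ of every spoke. Hence $d>a\ge tue+td>u^2e+ud$. With $d/e\le(1-u)/(1+u)$, this gives $(1-u)^2>u^2(1+u)$, which is false for $u>0.4777$.

\subsubsection{The cases \textup{(i)} and \textup{(ii)}}

If $c\ge xe$, then~\eqref{eq:wxt} gives
\[
w\le\frac{ac}{e^2}\le\frac{d^2}{4e^2}\le\frac14\Bigl(\frac{1-u}{1+u}\Bigr)^2<0.05204,
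\]
which is too small. So the second alternative of Lemma~\ref{lm:inner} holds. If $n\ge4p$, then $u>0.4777$, and~\eqref{eq:Omega} gives $w\le(1-u)^2/\bigl(8u(1+u)\bigr)<0.049$. Therefore $n<4p$ and $s<2p$. It follows that $k_z=3$ and $x=u^2$, and that the legs of $z$ end at $u^2b$, $ub$ and $b$.

Let $B'$ be the disc with base $[ub,b]$ cut off by the last two legs. For $0\le i<p$, the disc $f^i(B')$ is also cut off by two legs, and it is attached to the gate $f^iG$. A point of $Z$ inside $B'$ would thus have an orbit of at least $p$ points, different from that of $z$, and we would have $s\ge2p$. So $B'$ is a face, and it is a bigon. It contains the last strip of $F(R)$, which is not central. Lemma~\ref{lm:central} gives
\[
2ud\le(1-w)(1-u)b\le0.948\,(1-u)b .
\]
Taking $\Omega=0.948(1-u)/(2u)$ in~\eqref{eq:Omega}, we obtain
\[
w\le u^2\,\frac{0.948(1-u)-2u^3}{0.948+1.052\,u}.
\]
By estimate~\eqref{eq:A2} the right side is less than $0.0516$. This is the final contradiction.

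\medskip
Thus $m\ge p$ is impossible. By Proposition~\ref{prop:few} we have $m=0$, and Theorem~\ref{theo:gap} follows from Propositions~\ref{prop:poly} and~\ref{prop:unique}.

\section{Disc with $N$ punctures}\label{sec:disc}

\begin{Lemma}\label{lm:best}
Let $N\ge3$. Among the coprime pairs $p\le q$ with $p+q\le N$, the pair listed in Theorem~\ref{theo:main} is the only one that minimizes $\lambda_{p,q}$.
\end{Lemma}

\begin{proof}
The number $\lambda_{p,q}$ is the only root greater than $1$ of $(X^p-2)(X^q-2)=3$. So it strictly decreases when $p$ or $q$ increases. The equation can also be written
\begin{equation}\label{eq:cosh}
X^{(p+q)/2}+X^{-(p+q)/2}=2\bigl(X^{(q-p)/2}+X^{-(q-p)/2}\bigr).
\end{equation}
So, for a fixed sum $p+q$, the root strictly increases with $q-p$. This settles the case of odd $N$, and then the case $N=4k$.

For $N=4k+2$ it remains to compare $(2k-1,2k+3)$ with $(2k,2k+1)$. At $X=\lambda_{2k,2k+1}$ we have
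\[
X^{4k+2}-2X^{2k+3}-2X^{2k-1}+1=(X-1)\bigl(2X^{2k-1}(1+X-X^3)-1\bigr).
\]
If $k\le2$, then $X>1.34$ and this is negative, so $(2k,2k+1)$ is the better pair. If $k\ge3$, then $X<1.23$. So $1+X-X^3>0.36$ and $X^{2k-1}>2/X>1.6$. The expression is then positive, and $(2k-1,2k+3)$ is the better pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The values $\delta_3=\lambda_{1,2}$, $\delta_4=\lambda_{1,3}$ and $\delta_6=\lambda_{2,3}$ are known~\cite{SKL,LT}. Let $N\ge5$ with $N\ne6$, let $(p,q)$ be the listed pair, and put $\mu=\lambda_{p,q}$.

Take either pole of $\phi_{p,q}$ as the boundary, and puncture the $p+q$ one-pronged points. If $N=10$, puncture the other pole as well. This gives two $N$-braids of dilatation $\mu$. They are inequivalent, because they have different numbers of prongs at the boundary.

If $N\ne10,14$, then $p+q=N$ and $q-p\le N/4$. At $X=16^{1/N}$ the left side of~\eqref{eq:cosh} is $17/4$, and the right side is at most $3\sqrt2<17/4$. Hence $\mu^N<16$. If $N=14$, then $\mu<1.2226$ and $\mu^{14}<16.7$. If $N=10$, then $\mu<1.34373$, so $\mu^9<16$ and $\mu^{10}<19.2$.

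Now consider a pseudo-Anosov $N$-braid with dilatation at most $\mu$. Take the boundary as one pole and any other fixed point as the second. Then $n\le N$, so Theorem~\ref{theo:gap} applies. With Lemma~\ref{lm:best}, it shows that the map is conjugate to $\phi_{p,q}$. Its $p+q$ one-pronged points must be punctures. If $N\ne10$, there are no other punctures. If $N=10$, there is one more. It is a fixed point, and we may take it as the second pole. So the braid is one of the two described above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
A pseudo-Anosov map of the sphere with $N$ punctures has a fixed point. It therefore gives a braid on $N-1$ or $N$ strands, and $\delta_{N-1}\ge\delta_N$ by Theorem~\ref{theo:main}. Conversely, for $N\ge5$ the listed pair has $p\ge2$, so the boundary of a minimizing braid can be filled in. The second statement follows by taking the quotient by the hyperelliptic involution, as in~\cite{TZ}.
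\end{proof}

\appendix

\section{Two numerical estimates}

For all $\sigma>0$,
\begin{equation}\label{eq:A1}
h(\sigma):=\bigl(1+2/\sqrt\sigma\bigr)^2+38.4\,\sigma^3>19.3 .
\end{equation}
Indeed, $h$ is convex, with $h(0.46)>19.33$, $-1<h'(0.46)<0$ and $h'(0.47)>0$. So its minimum lies in $[0.46,0.47]$ and exceeds $19.32$.

For $0<u<1$,
\begin{equation}\label{eq:A2}
g(u):=u^2\,\frac{0.948(1-u)-2u^3}{0.948+1.052\,u}<0.0516 .
\end{equation}
Indeed, on the interval where $g$ is positive, its logarithmic derivative
\[
\frac2u-\frac{1.052}{0.948+1.052\,u}-\frac{0.948+6u^2}{0.948(1-u)-2u^3}
\]
is decreasing. It is positive at $0.39$, and it lies between $-0.1$ and $0$ at $0.4$. Hence $g\le g(0.4)\exp(0.001)$, and $g(0.4)<0.05153$.

\end{document}
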